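\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\Piv}{\mathrm{Piv}}
\newcommand{\C}{\mathcal{C}}

\begin{document}

\title{Finite generation of polymorphism clones is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mathbf{B}$ be a finite structure. The primitive positive definability of a relation in $\mathbf{B}$ can be tested on the homomorphisms from the finite powers of $\mathbf{B}$ to $\mathbf{B}$. A single power suffices for all relations exactly when the clone of polymorphisms of $\mathbf{B}$ is finitely generated. We prove that no algorithm decides whether this is the case, which settles the finite generation problem for clones given by relations. Undecidability holds for one relation on any fixed finite set with at least four elements. It also holds for finite digraphs, for idempotent clones on eight elements, and for the clones of primitive positive functions of finite algebras.
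\end{abstract}

\section*{Introduction}

Let $\mathbf{B}$ be a finite structure in a finite language. A \emph{polymorphism} of $\mathbf{B}$ is a homomorphism $\mathbf{B}^{n}\rightarrow \mathbf{B}$, with $n\geq 1$. The set $\Pol(\mathbf{B})$ of all polymorphisms is a \emph{clone}, that is, it contains the projections and is closed under composition. So there are two ways of specifying a clone by finite data, by generators and by relations, and there are two corresponding decision problems.

\begin{itemize}
\item The \emph{finite degree problem}: given finitely many operations on a finite set, decide whether the clone they generate has the form $\Pol(\mathbf{B})$.

\item The \emph{finite generation problem}: given $\mathbf{B}$, decide whether $\Pol(\mathbf{B})$ is finitely generated.
\end{itemize}

Moore \cite{mo} proved that the first problem is undecidable, using universes of unbounded size. To our knowledge the second has remained open. Every clone on two elements is finitely generated \cite{po}, and this fails on three elements \cite{ja-mu}. Tardos \cite{ta} found an eight-element poset whose clone of polymorphisms is not finitely generated; see \cite{ku-ma-za} for later work on posets and \cite{la} for general background. The main positive result is that a clone with a near-unanimity operation is finitely generated, a consequence of the Baker-Pixley Theorem \cite{ba-pi}. By a theorem of Barto \cite{ba}, this sufficient condition is decidable from $\mathbf{B}$.

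In this paper we show that the finite generation problem is undecidable, even if $\mathbf{B}$ has a single relation and its universe is a fixed four-element set.

Campercholi and Vaggione \cite{ca-va} replace the existence of a defining formula or term by a preservation condition on homomorphisms and products. Finite generation says that the number of factors in their condition for primitive positive definability can be bounded. We describe a clone explicitly and show that membership in it is equivalent to the preservation of one relation. Its operations have distinguished variables, called pivots, whose number cannot be increased by composition. Operations with many pivots exist only if large squares can be tiled. If the number of pivots is bounded, then each operation is given by cases from a finite list, and the cases can be merged into a term, much as in the term-interpolation results of \cite[Section 6]{ca-va}.

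Two other ingredients have precedents. Operations that react to exactly one occurrence of a special value go back to Janov and Mu\v{c}nik \cite{ja-mu}. Tilings were encoded in polymorphisms by Larrauri \cite{lar}, to prove undecidability results for promise constraint satisfaction problems. There the polymorphisms go from one structure to another and are not composed.

In Section 2 we relate finite generation to definability (Proposition \ref{one power}). In Section 3 we associate a clone to each system of square patterns, and prove that it is determined by a computable relation (Theorem \ref{one relation}). In Section 4 we characterize when this clone is finitely generated (Theorem \ref{characterization}). This yields the main result (Theorem \ref{main}), and shows that the arity of the generators has no computable bound (Corollary \ref{no bound}). In Section 5 we transfer the result to digraphs, idempotent clones and primitive positive functions (Theorems \ref{digraphs}, \ref{idempotent} and \ref{pp functions}).

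\section{Notation}

We write $[n]=\{1,\ldots ,n\}$. For $X\subseteq [n]$, let $1_{X}\in \{0,1\}^{n}$ be the characteristic tuple of $X$. Operations have positive arity, relations are non-empty, and $\pi _{i}$ denotes the $i$-th projection. If $R$ is a relation on $D$ we write $\Pol(R)$ for $\Pol((D,R))$, and we say that its members \emph{preserve} $R$. A formula is \emph{primitive positive} if it is an existentially quantified conjunction of atomic formulas.

Let $\C$ be a clone on a finite set $D$. The set $\C^{(n)}$ of its $n$-ary members is a subset of $D^{D^{n}}$, so we may regard it as a $|D|^{n}$-ary relation. This relation is preserved by every member of $\C$. Note that $\C$ is finitely generated iff it is generated by $\C^{(q)}$ for some $q$.

Let $f:D^{n}\rightarrow D$ and let $\mathcal{P}$ be a partition of $[n]$. We write $f_{\mathcal{P}}$ for the operation obtained by identifying the variables within each block; its variables are indexed by the blocks. A tuple \emph{fits} $\mathcal{P}$ if it is constant on each block. Such a tuple is also an argument of $f_{\mathcal{P}}$, and $f$ and $f_{\mathcal{P}}$ have the same value on it. Given $s$ tuples and $t$ coordinates, there is a partition with at most $|D|^{s}+t$ blocks which all the tuples fit and in which the given coordinates form singleton blocks.

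\section{Definability tested on a single power}

A function is \emph{primitive positive} in $\mathbf{B}$ if its graph is definable in $\mathbf{B}$ by a primitive positive formula. The following is the case of one finite structure in the characterizations of \cite[Section 5]{ca-va}. This case goes back to \cite{ge} and \cite{bkkr}.

\begin{theorem}
\label{semantical}Let $\mathbf{B}$ be a finite structure.

\begin{enumerate}
\item[(1)] A relation is definable in $\mathbf{B}$ by a primitive positive formula iff it is preserved by every polymorphism of $\mathbf{B}$.

\item[(2)] A function is primitive positive in $\mathbf{B}$ iff it commutes with every polymorphism of $\mathbf{B}$.
\end{enumerate}
\end{theorem}

The next consequence is a standard one.

\begin{proposition}
\label{one power}Let $\mathbf{B}$ be a finite structure and let $q\geq 1$. The following are equivalent:

\begin{enumerate}
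\item[(1)] $\Pol(\mathbf{B})$ is generated by its $q$-ary members.

\item[(2)] Every relation preserved by all homomorphisms $\mathbf{B}^{q}\rightarrow \mathbf{B}$ is definable in $\mathbf{B}$ by a primitive positive formula.
\end{enumerate}
\end{proposition}

\begin{proof}
(1)$\Rightarrow $(2). The operations preserving a relation form a clone, so Theorem \ref{semantical} applies.

(2)$\Rightarrow $(1). Let $\C$ be the clone generated by the $q$-ary polymorphisms, and let $f$ be an $n$-ary polymorphism. By (2) the relation $\C^{(n)}$ is primitive positive definable, so $f$ preserves it. Hence $f=f(\pi _{1},\ldots ,\pi _{n})\in \C^{(n)}$.
\end{proof}

\section{Clones determined by square patterns}

Fix a finite set $D$ containing four distinct elements $0,1,\star ,\infty $.

A \emph{pattern system} consists of an integer $k\geq 1$ and a set $\Sigma $ of maps $P:\{0,\ldots ,k\}^{2}\rightarrow \{\star ,\infty \}$ such that:

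\begin{enumerate}
\item[(S1)] If $P\in \Sigma $, then its transpose $(s,t)\mapsto P(t,s)$ is in $\Sigma $.

\item[(S2)] For each $P\in \Sigma $ there are $s,t<k$ with $P(s+1,t)\neq P(s,t+1)$.
\end{enumerate}

\noindent By (S2), every $P\in \Sigma $ takes the value $\star $. A map from $\mathbb{Z}^{2}$ or from $\{0,\ldots ,N\}^{2}$ to $\{\star ,\infty \}$ is \emph{legal} if each of its $(k+1)\times (k+1)$ subsquares, translated to the origin, belongs to $\Sigma $. We call $\Sigma $ \emph{solvable} if there is a legal map on $\mathbb{Z}^{2}$. By compactness, this holds iff there are legal maps on arbitrarily large finite squares.

\begin{lemma}
\label{domino}It is undecidable whether a pattern system is solvable.
\end{lemma}

\begin{proof}
We use the following theorem of Berger \cite{be}.

\begin{itemize}
\item Given a finite non-empty set $T$ and subsets $H,V\subseteq T^{2}$, it is undecidable whether there is a \emph{tiling} of $\mathbb{Z}^{2}$, i.e., a map to $T$ sending each pair $((s,t),(s+1,t))$ into $H$ and each pair $((s,t),(s,t+1))$ into $V$.
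\end{itemize}

\noindent Let $p=|T|+3$ and assume $T=\{0,\ldots ,p-4\}$. The \emph{code} of a tiling is obtained by replacing each tile $\tau $ by the block on $\{0,\ldots ,p-1\}^{2}$ which has $\star $ at $(0,0)$, $(1,0)$ and $(\tau ,2)$, and $\infty $ elsewhere. Call two horizontally adjacent cells with value $\star $ a \emph{corner}. In a code, the corners are exactly the pairs $(0,0),(1,0)$ of the blocks, and no two vertically adjacent cells both have value $\star $.

Let $k=2p$. Let $\Sigma _{0}$ be the set of $(k+1)\times (k+1)$ subsquares of codes of tilings of a $3\times 3$ square, and let $\Sigma $ consist of the members of $\Sigma _{0}$ and their transposes. Every $k\times k$ subsquare of a member of $\Sigma _{0}$ contains a corner. In particular, each $P\in \Sigma _{0}$ has a corner $(s,t),(s+1,t)$ with $s,t<k$, and then $P(s+1,t)=\star $ and $P(s,t+1)=\infty $. So $\Sigma $ is a pattern system.

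The code of a tiling of $\mathbb{Z}^{2}$ is legal. Conversely, let $\sigma $ be legal on $\mathbb{Z}^{2}$. Two $(k+1)\times (k+1)$ subsquares that differ by a unit shift have a $k\times k$ square in common. If one of them is in $\Sigma _{0}$, they share a corner, and so the other one is in $\Sigma _{0}$ as well, since transposes of members of $\Sigma _{0}$ have no corners. Thus, after transposing $\sigma $ if necessary, all these subsquares are in $\Sigma _{0}$. The division of such a subsquare into blocks is determined by any one of its corners, so the divisions agree and cut $\mathbb{Z}^{2}$ into $p\times p$ blocks. Any two adjacent blocks lie in a common subsquare. Hence they represent tiles related by $H$ or $V$, as required, and $\sigma $ is the code of a tiling.
\end{proof}

\subsection*{Plain and marked operations}

Let $x\in D^{n}$ and $J\subseteq [n]$. We say that $x$ is \emph{$J$-plain} if $x_{j}\in \{0,1\}$ for all $j\in J$. We say that $x$ is \emph{$J$-marked at $i$} if $i\in J$, $x_{i}=\star $ and $x$ is $(J\setminus \{i\})$-plain.

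Suppose $f:D^{n}\rightarrow D$ depends only on the coordinates in $J$. We call $f$

\begin{itemize}
\item \emph{plain with support $J$} if $f(x)\in \{0,1\}$ for all $J$-plain $x$, and $f(x)=\infty $ for all other $x$;

\item \emph{marked with support $J$} if all values of $f$ lie in $\{\star ,\infty \}$, and $f(x)=\star $ implies that $x$ is $J$-marked at some $i$.
\end{itemize}

\noindent In both cases $f(x)=\infty $ whenever $x_{j}=\infty $ for some $j\in J$. So the support is unique unless $f$ is constantly $\infty $. Projections, plain operations and marked operations are told apart by their diagonals $\delta (d)=f(d,\ldots ,d)$. The marked ones are those with $\del(0)=\infty $, and among the others the projections are those with $\delta (\star )=\star $.

A \emph{pivot} of a marked operation $f$ with support $J$ is an $i\in J$ such that $f(x)=\star $ for some $x$ with $x_{i}=\star $. We write $\Piv(f)$ for the set of pivots. By convention, projections and plain operations have no pivots. For non-empty $K\subseteq [n]$ and $c\in \{0,1\}^{[n]\setminus K}$, the \emph{section} $f_{K}^{c}:D^{K}\rightarrow D$ is obtained from $f$ by giving the variables outside $K$ the values $c$.

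Now fix a pattern system $\Sigma $. A function $h:D^{K}\rightarrow \{\star ,\infty \}$ with $|K|=2k+1$ is a \emph{window} if there are $P\in \Sigma $ and a partition $K=\{i\}\cup L\cup M$, with $|L|=|M|=k$, such that
\begin{equation*}
h(y)=P\Big(\sum_{j\in L}y_{j},\ \sum_{j\in M}y_{j}\Big)\qquad \text{whenever }y\text{ is }K\text{-marked at }i.
\end{equation*}
Every window takes the value $\star $. A marked operation $f$ is \emph{admissible} if, for all $K\subseteq \Piv(f)$ with $|K|=2k+2$ and all $c$, one of the following holds:

\begin{itemize}
\item $f_{K}^{c}$ is constantly $\infty $;

\item every function obtained from $f_{K}^{c}$ by fixing one variable to $0$ or $1$ is a window.
\end{itemize}

\noindent Let $\C_{\Sigma }$ consist of the projections, the plain operations and the admissible marked operations.

\begin{lemma}
\label{composition}$\C_{\Sigma }$ is a clone. For every $N$, its members with at most $N$ pivots form a subclone.
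\end{lemma}

\begin{proof}
Say that a marked operation $h$ is \emph{derived} from a marked operation $g$ if there is an injection $\iota :\Piv(h)\rightarrow \Piv(g)$ with the following property. Each section of $h$ on a set $K\subseteq \Piv(h)$ is either constantly $\infty $ or, after renaming variables by $\iota $, a section of $g$ on $\iota (K)$. In this case $h$ has no more pivots than $g$, and $h$ is admissible if $g$ is.

Let $h=f(g_{1},\ldots ,g_{m})$ with $f,g_{1},\ldots ,g_{m}\in \C_{\Sigma }$. We may assume that $f$ is not a projection. It suffices to show that $h$ is plain, constantly $\infty $, or derived from one of $f,g_{1},\ldots ,g_{m}$.

Let $J$ be a support of $f$ and $J_{j}$ a support of $g_{j}$, where $\pi _{i}$ is given the support $\{i\}$. Put
\begin{equation*}
S=\{j\in J:g_{j}\text{ is marked}\},\qquad U=\bigcup_{j\in J\setminus S}J_{j}.
\end{equation*}
For $j\in S$ we never have $g_{j}(x)\in \{0,1\}$. For $j\in J\setminus S$ we have $g_{j}(x)\in \{0,1\}$ iff $x$ is $J_{j}$-plain. Thus, if $f$ is plain and $S=\emptyset $, then $h$ is plain with support $U$. If $f$ is plain and $S\neq \emptyset $, or if $f$ is marked and $|S|\geq 2$, then $h$ is constantly $\infty $. Two cases remain.

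Suppose $f$ is marked and $S=\{j\}$. Then $h(x)=\star $ iff $g_{j}(x)=\star $ and

\begin{enumerate}
\item[(i)] $f$ has value $\star $ on the tuples with $\star $ at $j$ and $g_{l}(x)$ at each $l\in J\setminus \{j\}$.
\end{enumerate}

\noindent Condition (i) depends only on $x|_{U}$, and it implies that $x$ is $U$-plain. Hence $h$ is marked with support $J_{j}\cup U$, and $\Piv(h)\subseteq \Piv(g_{j})\setminus U$. If $K\subseteq \Piv(h)$, then any assignment $c$ outside $K$ decides (i). So $h_{K}^{c}$ is either $(g_{j})_{K}^{c}$ or constantly $\infty $, and $h$ is derived from $g_{j}$.

Suppose $f$ is marked and $S=\emptyset $. If $h(x)=\star $, then $(g_{1}(x),\ldots ,g_{m}(x))$ is $J$-marked at some $j\in \Piv(f)$. Plain operations omit the value $\star $, so $g_{j}=\pi _{i}$ for some $i$ with $x_{i}=\star $. For each $l\in J\setminus \{j\}$ the tuple $x$ is $J_{l}$-plain, and in particular $i\notin J_{l}$. Thus $x$ is $U$-marked at $i$, which shows that $h$ is marked with support $U$.

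The same argument shows that each $i\in \Piv(h)$ lies in $J_{j}$ for a unique $j\in J$, and that $j\in \Piv(f)$ and $g_{j}=\pi _{i}$. Putting $\iota (i)=j$ we get an injection. Let $K\subseteq \Piv(h)$ and let $c$ assign values in $\{0,1\}$ outside $K$. For $l\in J\setminus \iota (K)$ we have $J_{l}\cap K=\emptyset $, so $c$ determines the value of $g_{l}$, and this value is $0$ or $1$. Hence $h_{K}^{c}$ is a section of $f$ on $\iota (K)$, and $h$ is derived from $f$.
\end{proof}

\subsection*{A preservation condition for membership}

Let
\begin{equation*}
r=|D|^{2k+4}+2k+2,\qquad R_{\Sigma }=\C_{\Sigma }^{(r)}.
\end{equation*}
Membership in $\C_{\Sigma }$ can be checked from the table of an operation, so $R_{\Sigma }$ is computable from $\Sigma $. Passing through identifications of variables, as in (3) below, is a standard way of proving that a clone is determined by a relation (see \cite{ro-sz}).

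\begin{theorem}
\label{one relation}For $f:D^{n}\rightarrow D$, the following are equivalent:

\begin{enumerate}
\item[(1)] $f\in \C_{\Sigma }$.

\item[(2)] $f$ preserves $R_{\Sigma }$.

\item[(3)] $f_{\mathcal{P}}\in \C_{\Sigma }$ for every partition $\mathcal{P}$ of $[n]$ with at most $r$ blocks.
\end{enumerate}
\end{theorem}

\begin{proof}
(1)$\Rightarrow $(2). This holds because $\C_{\Sigma }$ is a clone.

(2)$\Rightarrow $(3). Applying $f$ to suitable $r$-ary projections gives $f_{\mathcal{P}}$, up to dummy variables.

(3)$\Rightarrow $(1). All partitions below are chosen with at most $r$ blocks. This is possible since we never prescribe more than $2k+4$ tuples and $2k+2$ singleton blocks. The operations $f_{\mathcal{P}}$ have the same diagonal, so they are all projections, all plain, or all marked.

Suppose they are projections. Then $f(1_{\emptyset })=0$ and $f(1_{[n]})=1$. Choose a minimal $X$ with $f(1_{X})=1$. If $X$ could be split into two non-empty sets, then a partition having these two sets as blocks would contradict minimality. So $X=\{i\}$ for some $i$. Given $x$, take a partition $\mathcal{P}$ which $x$ fits and which has $\{i\}$ as a block. Since $f(1_{\{i\}})=1$, the operation $f_{\mathcal{P}}$ is the projection onto this block. Hence $f(x)=x_{i}$.

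Now suppose they are all plain or all marked. We may assume that $f(a)\neq \infty $ for some $a$. Call $X\subseteq [n]$ \emph{heavy} if $f$ has value $\infty $ on the tuple obtained from $a$ by writing $\infty $ at all coordinates in $X$. Let $J$ be the set of those $j$ for which $\{j\}$ is heavy. From now on we use only partitions that $a$ fits.\medskip

\noindent \textbf{Claim.} The support of $f_{\mathcal{P}}$ consists of the blocks that meet $J$.\medskip

\noindent Proof. As $f_{\mathcal{P}}(a)\neq \infty $, a union of blocks is heavy iff it includes a block of the support. Apply this to a partition which $1_{X}$ and $1_{Y}$ fit. It follows that $X\cup Y$ is heavy iff $X$ or $Y$ is. The empty set is not heavy, so a set is heavy iff it meets $J$. The claim follows.\medskip

Let $x$ and $x^{\prime }$ differ only at some $j\notin J$. Using a partition which $x$ fits and which has $\{j\}$ as a block, we get $f(x)=f(x^{\prime })$. So $f$ depends only on the coordinates in $J$. If the $f_{\mathcal{P}}$ are plain, then the Claim, applied to a partition that $x$ fits, shows that $f(x)\in \{0,1\}$ if $x$ is $J$-plain and $f(x)=\infty $ otherwise. Thus $f$ is plain.

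Assume the $f_{\mathcal{P}}$ are marked. Then all values of $f$ lie in $\{\star ,\infty \}$. If $f(x)=\star $, a partition that $x$ fits shows that $x_{i}=\star $ for some $i\in J$. Refine it so that $\{i\}$ is a block. By the Claim, $x$ has value $0$ or $1$ on all other blocks meeting $J$. So $x$ is $J$-marked at $i$, and $f$ is marked with support $J$.

It remains to check admissibility. Let $K\subseteq \Piv(f)$ have $2k+2$ elements and let $c\in \{0,1\}^{[n]\setminus K}$. For each $i\in K$ choose a tuple $x^{i}$ witnessing that $i$ is a pivot. Take a partition $\mathcal{P}$ in which the elements of $K$ form singleton blocks, and which is fitted by $a$, by all the $x^{i}$, and by $c$ extended with zeros. These singleton blocks are pivots of $f_{\mathcal{P}}$, and $f_{K}^{c}$ is a section of $f_{\mathcal{P}}$ on them. Since $f_{\mathcal{P}}$ is admissible, $f_{K}^{c}$ has the required form.
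\end{proof}

\section{Finite generation}

The first two lemmas compare the number of pivots with the size of legal squares.

\begin{lemma}
\label{squares to pivots}Let $n>2k$. If there is a legal map on $\{0,\ldots ,n\}^{2}$, then $\C_{\Sigma }$ has a member with at least $n-2k$ pivots.
\end{lemma}

\begin{proof}
Let $\sigma $ be such a map, and define a marked operation with support $[n]$ by
\begin{equation*}
f(x)=\left\{
\begin{array}{ll}
\sigma \big(\sum_{j<i}x_{j},\ \sum_{j>i}x_{j}\big) & \text{if }x\text{ is }[n]\text{-marked at }i, \\
\infty & \text{otherwise.}
\end{array}
\right.
\end{equation*}
Every section of $f$ on a set $K$ of size $2k+1$ is a window: take the median of $K$ as $i$, and the smaller and the larger elements as $L$ and $M$. So $f$ is admissible. As $\sigma $ takes the value $\star $ on $\{0,\ldots ,k\}^{2}$, every $i$ with $k<i\leq n-k$ is a pivot.
\end{proof}

\begin{lemma}
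\label{pivots to squares}If $\C_{\Sigma }$ has members with arbitrarily many pivots, then $\Sigma $ is solvable.
\end{lemma}

\begin{proof}
Fix $N>k$. We find a legal map on $\{0,\ldots ,N\}^{2}$. Take $f\in \C_{\Sigma }$ such that $I=\Piv(f)$ has at least $2k+2$ elements and is large enough for the application of Ramsey's theorem below. Choose $x$ with $f(x)=\star $ and with value $0$ outside the support of $f$. Then $x$ has $\star $ at one element $i_{0}$ of $I$, and all its other entries are in $\{0,1\}$. Let $g:D^{I}\rightarrow \{\star ,\infty \}$ be the section of $f$ obtained by fixing the variables outside $I$ as in $x$.\medskip

\noindent \textbf{Claim.} Every section of $g$ on a set of size $2k+1$ is a window.\medskip

\noindent Proof. Consider the pairs $(K,c)$ with $K\subseteq I$, $|K|=2k+1$ and $c\in \{0,1\}^{I\setminus K}$. Call two of them neighbours if both arise from a single pair $(K^{\prime },c^{\prime })$ with $|K^{\prime }|=2k+2$ by fixing one coordinate of $K^{\prime }$. Each pair is its own neighbour. In passing to a neighbour we can change any entry of $c$, or exchange an element of $K$ with one outside $K$. So the resulting graph is connected.

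By admissibility, if $g_{K}^{c}$ takes the value $\star $, then the sections given by all neighbours of $(K,c)$ are windows, and hence take the value $\star $ too. Finally, $g_{K}^{c}$ does take this value when $i_{0}\in K$ and $c$ agrees with $x$. This proves the claim.\medskip

For all $s,t\geq 0$ with $s+t\leq 2N$, colour the $(s+t+1)$-element subsets $X$ of $I$ as follows. The colour of $X$ is the value of $g$ on the tuple that has $\star $ at the $(s+1)$-th smallest element of $X$, has $1$ at the other elements of $X$, and has $0$ elsewhere. By Ramsey's theorem there is a set $H\subseteq I$ of size $2N+1$ that is homogeneous for each of these finitely many colourings. Let $\sigma (s,t)$ be the corresponding colour. We show that $\sigma $ is legal on $\{0,\ldots ,N\}^{2}$.

Let $0\leq a,b\leq N-k$. Let $K$ consist of the middle $2k+1$ elements of $H$. Let $c$ have value $1$ at $a$ elements of $H$ below $K$ and at $b$ elements of $H$ above $K$, and value $0$ elsewhere. By the Claim, $g_{K}^{c}$ is a window, say with data $P,i,L,M$. So, for every $y$ that is $K$-marked at $i$,
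\begin{equation}
P\Big(\sum_{j\in L}y_{j},\sum_{j\in M}y_{j}\Big)=\sigma \Big(a+\sum_{j\in K,\,j<i}y_{j},\ b+\sum_{j\in K,\,j>i}y_{j}\Big).  \tag{i}
\end{equation}
Suppose some $j\in L$ and $l\in M$ lie on the same side of $i$. Given $s,t<k$, take $y$ with $y_{j}=1$, $y_{l}=0$, with $s$ further ones in $L$, and with $t$ ones in $M$. Interchanging $y_{j}$ and $y_{l}$ does not change the right side of (i). Hence $P(s+1,t)=P(s,t+1)$ for all $s,t<k$, contrary to (S2).

Therefore $L$ and $M$ are the two sides of $i$ in $K$. Now (i) says that the map $(s,t)\mapsto \sigma (a+s,b+t)$ on $\{0,\ldots ,k\}^{2}$ is $P$ or its transpose. By (S1) it belongs to $\Sigma $.
\end{proof}

Next we turn a definition by cases into a term.

\begin{lemma}
\label{cases}Let $N\geq 1$. If every member of $\C_{\Sigma }$ has at most $N$ pivots, then $\C_{\Sigma }$ is generated by its members of arity at most $N+|D|^{N}$.
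\end{lemma}

\begin{proof}
The plain operations with empty support and the marked operations without pivots are constant, so they are generated by unary members. Let $\nu $ be the binary plain operation with support $\{1,2\}$ that extends the Sheffer stroke. For $J\neq \emptyset $, each Boolean function of the variables in $J$ is given by a term in the Sheffer stroke which is not a variable and in which exactly the variables in $J$ occur. Interpreted by $\nu $, this term gives the corresponding plain operation with support $J$. So all plain operations are generated.

Let $f\in \C_{\Sigma }$ be marked, with support $J$ and with $I=\Piv(f)\neq \emptyset $. Put $m=|D|^{N}$. There are at most $2^{m}$ distinct sections of $f$ on $I$. List them, with repetitions allowed, as $(s_{z})_{z\in \{0,1\}^{m}}$. Define $u:D^{I}\times D^{m}\rightarrow D$ by
\begin{equation*}
u(y,z)=\left\{
\begin{array}{ll}
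s_{z}(y) & \text{if }z\in \{0,1\}^{m}, \\
\infty & \text{otherwise.}
\end{array}
\right.
\end{equation*}
Then $u$ is marked, with all its variables in the support, and its pivots lie in $I$. Every section of $u$ on a subset of $I$ is a section of $f$ on the same subset. Hence $u$ is admissible.

The section $f_{I}^{c}$ depends only on $c|_{J\setminus I}$. So we can choose plain operations $p_{1},\ldots ,p_{m}$ with support $J\setminus I$ such that
\begin{equation*}
s_{(p_{1}(x),\ldots ,p_{m}(x))}=f_{I}^{c}
\end{equation*}
whenever $x$ agrees with $c$ on $J\setminus I$. We claim that
\begin{equation*}
f(x)=u(x|_{I},p_{1}(x),\ldots ,p_{m}(x)).
\end{equation*}
If $x$ is $(J\setminus I)$-plain, this holds by the choice of the $p_{j}$. Otherwise the right side is $\infty $ because $p_{1}(x)=\infty $. The left side is also $\infty $, since $f(x)=\star $ would make $x$ a tuple that is $J$-marked at an element of $I$. As $u$ has arity at most $N+m$, the lemma follows.
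\end{proof}

\begin{theorem}
\label{characterization}Let $\Sigma $ be a pattern system and let $\mathbf{B}=(D,R_{\Sigma })$. The following are equivalent:

\begin{enumerate}
\item[(1)] $\Pol(\mathbf{B})$ is finitely generated.

\item[(2)] There is $q$ such that every relation preserved by all homomorphisms $\mathbf{B}^{q}\rightarrow \mathbf{B}$ is definable in $\mathbf{B}$ by a primitive positive formula.

\item[(3)] The number of pivots of the members of $\C_{\Sigma }$ is bounded.

\item[(4)] $\Sigma $ is not solvable.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{one relation} we have $\Pol(\mathbf{B})=\C_{\Sigma }$.

(1)$\Leftrightarrow $(2). This is Proposition \ref{one power}.

(1)$\Rightarrow $(3). A $q$-ary operation has at most $q$ pivots. By Lemma \ref{composition}, the same holds for every operation generated by $\C_{\Sigma }^{(q)}$.

(3)$\Rightarrow $(1). This is Lemma \ref{cases}.

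(3)$\Leftrightarrow $(4). Apply Lemmas \ref{squares to pivots} and \ref{pivots to squares}.
\end{proof}

\begin{theorem}
\label{main}Let $D$ be a finite set with at least four elements. There is no algorithm which, given a relation $R$ on $D$, decides whether $\Pol(R)$ is finitely generated.
\end{theorem}

\begin{proof}
The relation $R_{\Sigma }$ is computable from $\Sigma $. So the result follows from Theorem \ref{characterization} and Lemma \ref{domino}.
\end{proof}

\begin{corollary}
\label{no bound}Let $D$ be a finite set with at least four elements. There is no computable function $b$ such that, for every $m$-ary relation $R$ on $D$, if $\Pol(R)$ is finitely generated then it is generated by its $b(m)$-ary members.
\end{corollary}

\begin{proof}
Suppose $b$ exists. Given $\Sigma $, let $m$ be the arity of $R_{\Sigma }$ and put $n=b(m)+2k+1$. If $\Sigma $ is solvable, there is a legal map on $\{0,\ldots ,n\}^{2}$. If it is not, then by Theorem \ref{characterization} and Lemma \ref{composition} every member of $\C_{\Sigma }$ has at most $b(m)$ pivots, and by Lemma \ref{squares to pivots} there is no such map. So a finite search decides solvability, contradicting Lemma \ref{domino}.
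\end{proof}

\section{Applications to special classes of clones}

In this section $D=\{0,1,\star ,\infty \}$. For a pattern system $\Sigma $ we write $\C=\C_{\Sigma }$ and $R=R_{\Sigma }\subseteq D^{m}$. In each application we compute from $\Sigma $ a description of a clone that is finitely generated iff $\C$ is. Undecidability then follows from Theorem \ref{characterization} and Lemma \ref{domino}.

\subsection*{Digraphs}

Theorem \ref{main} fixes the universe and lets the arity grow. We can instead fix the arity.

\begin{theorem}
\label{digraphs}It is undecidable whether the clone of polymorphisms of a finite digraph, with loops allowed, is finitely generated.
\end{theorem}

\begin{proof}
Let
\begin{equation*}
R^{+}=\{(z,\vec{x},z^{\prime })\in D\times D^{m}\times D:\vec{x}\in R\text{ or }z=\infty \text{ or }z^{\prime }=\infty \}.
\end{equation*}
First we show that $\Pol(R^{+})=\C$. Apply a plain or marked $f\in \C$ to members of $R^{+}$, and suppose that neither end of the result is $\infty $. Then no argument in the support of $f$ has $\infty $ at an end, so these arguments have their middle parts in $R$. The other middle parts can be replaced by members of $R$ without changing the result. Hence the middle part of the result is in $R$.

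Conversely, let $f$ preserve $R^{+}$. We may assume $f(a)\neq \infty $ for some $a$. Applying $f$ to tuples $(a_{i},\vec{x}^{\,i},a_{i})$ with $\vec{x}^{\,i}\in R$ shows that $f$ preserves $R$.

Let $\mathbf{G}$ be the digraph on $D^{m+1}$ with an edge $(z,\vec{x})\rightarrow (\vec{x},z^{\prime })$ for each $(z,\vec{x},z^{\prime })\in R^{+}$. Since
\begin{equation*}
(z,\vec{x})\rightarrow (\vec{x},\infty )\leftarrow (\infty ,\vec{x})\rightarrow (\vec{x},z^{\prime })
\end{equation*}
always holds, the existence of a path of this shape defines the relation consisting of \emph{all} pairs $((z,\vec{x}),(\vec{x},z^{\prime }))$. By Theorem \ref{semantical}, each $n$-ary polymorphism $F$ of $\mathbf{G}$ preserves this relation.

Regard the components $F_{0},\ldots ,F_{m}$ of $F$ as functions of $U_{0},\ldots ,U_{m}\in D^{n}$, where $U_{j}$ lists the $j$-th entries of the arguments. Then
\begin{equation*}
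F_{j+1}(U_{0},\ldots ,U_{m})=F_{j}(U_{1},\ldots ,U_{m+1})
\end{equation*}
for all $j<m$ and all $U_{0},\ldots ,U_{m+1}$. Iterating this from left to right shows that $F_{j}(U_{0},\ldots ,U_{m})$ does not depend on $U_{0},\ldots ,U_{j-1}$. Iterating it from right to left shows that it does not depend on $U_{j+1},\ldots ,U_{m}$. Using the equation once more, we see that $F$ is the coordinatewise action of a single operation $f$ on $D$. Such an action preserves the edges iff $f$ preserves $R^{+}$. Thus $\Pol(\mathbf{G})$ is isomorphic to $\C$.
\end{proof}

\subsection*{Idempotent clones}

A clone is \emph{idempotent} if its members satisfy $f(x,\ldots ,x)=x$, that is, if they preserve all singletons.

\begin{theorem}
\label{idempotent}The finite generation problem is undecidable for relational structures on a fixed eight-element set that have all singletons among their relations.
\end{theorem}

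\begin{proof}
Let $E=D\times \{0,1\}$, and write its elements as $u=(u^{\prime },u^{\prime \prime })$. Let $\mathbf{E}$ have as relations the singletons, the relation $u^{\prime \prime }=v^{\prime \prime }$, and
\begin{equation*}
\{(u_{1},\ldots ,u_{m}):u_{1}^{\prime \prime }=\ldots =u_{m}^{\prime \prime }\text{ and }(u_{1}^{\prime },\ldots ,u_{m}^{\prime })\in R\}.
\end{equation*}
Identify $E^{n}$ with $D^{n}\times \{0,1\}^{n}$. The only idempotent members of $\C$ are the projections. So the polymorphisms of $\mathbf{E}$ are exactly the maps
\begin{equation*}
F(x,c)=(F_{c}(x),\varphi (c)),
\end{equation*}
where $\varphi $ is idempotent, each $F_{c}$ is in $\C$, and $F_{c}$ is a projection when $c$ is constant. Call the $F_{c}$ the \emph{slices} of $F$. Every member of $\C$ of arity at least two is a slice of a polymorphism, and slices of composites are composites of slices. Hence, if $\Pol(\mathbf{E})$ is finitely generated, so is $\C$.

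Conversely, suppose $\C$ is generated by $\C^{(q)}$, with $q\geq 2$. Let $\mathcal{D}$ be generated by the polymorphisms of $\mathbf{E}$ of arity at most $q+2$. We show that each polymorphism $F$, written as above, is in $\mathcal{D}$.

Fix a non-constant $c$, say with $c_{i}=0$ and $c_{j}=1$. For $g\in \C^{(q)}$, the clone $\mathcal{D}$ contains
\begin{equation*}
\hat{g}(u_{1},\ldots ,u_{q},v,w)=\left\{
\begin{array}{ll}
(g(u_{1}^{\prime },\ldots ,u_{q}^{\prime }),u_{1}^{\prime \prime }) & \text{if }(v^{\prime \prime },w^{\prime \prime })=(0,1), \\
u_{1} & \text{otherwise.}
\end{array}
\right.
\end{equation*}
In a term for $F_{c}$, replace each $g$ by $\hat{g}$, with the $i$-th and $j$-th variables as $v$ and $w$. This gives a member of $\mathcal{D}$ whose slice at $c$ is $F_{c}$. Using the polymorphism $(u,v)\mapsto (u^{\prime },v^{\prime \prime })$, with the $i$-th or the $j$-th variable as $v$, we can also make its second component at $c$ equal to $\varphi (c)$. So some $G^{c}\in \mathcal{D}$ agrees with $F$ on $D^{n}\times \{c\}$.

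Let $s(u_{1},u_{2},v,w)$ be $u_{1}$ if $(v^{\prime \prime },w^{\prime \prime })=(0,1)$, and $u_{2}$ otherwise. Then $s\in \mathcal{D}$. Given an $n$-ary $G\in \mathcal{D}$, nest $s$ over all pairs $(i,j)$ with $c_{i}=0$ and $c_{j}=1$. We obtain a member of $\mathcal{D}$ that equals $G^{c}$ on $D^{n}\times \{c\}$ and equals $G$ elsewhere.

It therefore suffices to find $G\in \mathcal{D}$ agreeing with $F$ for the two constant tuples $c$. If the slices of $F$ at $(0,\ldots ,0)$ and $(1,\ldots ,1)$ are $\pi _{i}$ and $\pi _{j}$, let $G(\vec{u})$ be $u_{i}$ if $u_{i}^{\prime \prime }=0$, and $u_{j}$ otherwise. This is a polymorphism depending on at most two variables, so it lies in $\mathcal{D}$.
\end{proof}

\subsection*{Primitive positive functions}

The primitive positive functions of a finite algebra form a clone. In \cite[Section 5]{ca-va} this clone is computed for the three-element Stone algebra and for the four-element simple De Morgan algebra. In both cases it is generated by the basic operations and one further function. In general one cannot decide whether such a finite description exists.

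For a set $F$ of operations on $E$, let $F^{\ast }$ be the clone of operations commuting with every member of $F$. We have $F^{\ast \ast \ast }=F^{\ast }$, and by Theorem \ref{semantical} the primitive positive functions of a finite algebra $(E,F)$ form the clone $F^{\ast \ast }$. The next lemma is due to Burris and Willard \cite{bu-wi}. We include a proof because we need an explicit bound.

\begin{lemma}
\label{burris-willard}Let $\mathcal{D}$ be a clone on a set $E$ with $e$ elements, and let $q=e^{e^{4}}+1$. Then $(\mathcal{D}^{(q)})^{\ast }=\mathcal{D}^{\ast }$.
\end{lemma}

\begin{proof}
Let $g:E^{n}\rightarrow E$ commute with all members of $\mathcal{D}^{(q)}$, and let $f\in \mathcal{D}$ act on $E^{n}$ coordinatewise. We first show that $f$ preserves $\ker g$, changing one argument at a time.

Let $g(a)=g(b)$, $a^{\prime }=f(a,c_{1},\ldots ,c_{l})$ and $b^{\prime }=f(b,c_{1},\ldots ,c_{l})$. Partition $[n]$ according to the values of $(a,b,a^{\prime },b^{\prime })$, and choose a representative in each block. Change each $c_{j}$ so that throughout each block it has its value at the representative. This does not change $a^{\prime }$ or $b^{\prime }$, and it leaves at most $q-1$ distinct tuples $c_{j}$. Identifying variables of $f$, we get $g(a^{\prime })=g(b^{\prime })$. The other arguments of $f$ are treated in the same way.

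To check that $g(f(a_{0},\ldots ,a_{l}))=f(g(a_{0}),\ldots ,g(a_{l}))$, we may now replace each $a_{j}$ by a fixed representative of its $\ker g$-class. At most $e$ distinct tuples remain, so the equality follows by identifying variables again.
\end{proof}

\begin{theorem}
\label{pp functions}It is undecidable whether the clone of primitive positive functions of a finite algebra in a finite language is finitely generated.
\end{theorem}

\begin{proof}
Let $E=D\times R$. The clone $\C$ acts coordinatewise on $E$. This action is faithful, so it gives a clone $\mathcal{D}$ isomorphic to $\C$. Let $G$ consist of the operations
\begin{equation*}
(d,\vec{x})\circ (d^{\prime },\vec{y})=(d,\vec{y}),\qquad p_{j}(d,\vec{x})=(x_{j},\vec{x})\quad (j\in [m]).
\end{equation*}
An operation on $E$ commutes with $\circ $ iff it has the form $f\times h$, with $f$ an operation on $D$ and $h$ an operation on $R$. It then commutes with all the $p_{j}$ iff $h$ is the coordinatewise action of $f$, which is possible exactly when $f\in \Pol(R)=\C$. Hence $G^{\ast }=\mathcal{D}$.

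Take $q$ as in Lemma \ref{burris-willard}. The algebra $(E,\mathcal{D}^{(q)})$ has finitely many operations and is computable from $\Sigma $. Its clone of primitive positive functions is
\begin{equation*}
(\mathcal{D}^{(q)})^{\ast \ast }=\mathcal{D}^{\ast \ast }=G^{\ast \ast \ast }=G^{\ast }=\mathcal{D},
\end{equation*}
and this is finitely generated iff $\C$ is.
\end{proof}

By Post's theorem \cite{po} the finite generation problem is trivial on two elements, and by Theorem \ref{main} it is undecidable on four or more. Our construction uses each of $0,1,\star ,\infty $ in a different role, and we have not settled the remaining size. Is there an algorithm which, given a relation $R$ on a three-element set, decides whether $\Pol(R)$ is finitely generated?

\end{document}
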